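\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\IR{\mathbb{R}}
\def\IC{\mathbb{C}}
\def\H{\mathcal{H}}
\newcommand{\db}{\bar\partial}
\newcommand{\dmin}{d_{\min}}
\newcommand{\dmax}{d_{\max}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Form uniqueness and pluripolar sets]{Uniqueness of form extensions for the Hodge Laplacian and pluripolar sets}
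\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniqueness of form extensions for differential forms on incomplete K\"ahler manifolds, where domination of semigroups is not available. We show that a proper closed subset of a compact K\"ahler manifold is pluripolar if and only if the minimal and the maximal exterior derivative agree in all degrees for every K\"ahler metric on its complement that dominates the ambient metric. Neither an upper bound on the metric nor a curvature bound is assumed. The proof rests on a weighted estimate on complete K\"ahler manifolds whose constant depends only on the dimension.
\end{abstract}

\maketitle

\section*{Introduction}

On an incomplete Riemannian manifold the energy $\norm{du}^2$ has two natural closed realizations. One belongs to the closure $\dmin$ of the exterior derivative on compactly supported smooth forms. The other belongs to the operator $\dmax$ on all $L^2$-forms whose distributional derivative is in $L^2$. For functions they lead to Dirichlet and Neumann boundary conditions, and they agree if the Cauchy boundary is polar \cite{GM}. Lenz, Schmidt and Wirth \cite{LSW} showed that this uniqueness is inherited by dominated forms, in particular by all covariant Schr\"odinger forms with nonnegative potential.

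The Hodge Laplacian is not covered by this principle, because its Weitzenb\"ock term need not be bounded below. In fact, uniqueness does not pass from functions to differential forms even on K\"ahler surfaces (Example~\ref{nil}). The equality $\dmin=\dmax$ in all degrees is known as the $L^2$-Stokes theorem, and it says that there is only one $L^2$ de Rham complex. It holds on complete manifolds \cite{Gaf}, on cones and horns under a topological condition \cite{Che}, and on conformal complex cones \cite{BL93}. For projective varieties with the induced metric it was proved for functions in \cite{LT}. For isolated singularities it was proved outside the two middle degrees in \cite{GL}, following \cite{Ohs,PS}. In the incomplete case these proofs all use precise information on the metric near the boundary.

For functions there is a criterion that needs no such information. Fukushima and Okada \cite{FO} characterized pluripolar sets as the sets that are polar for all Dirichlet forms associated with bounded plurisubharmonic functions. Their theory depends on the Markov property, which is lost in positive degree.

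We show that pluripolarity nevertheless governs the whole de Rham complex. Let $X$ be a compact K\"ahler manifold and $E$ a proper closed subset. Call a K\"ahler metric on $X\setminus E$ admissible if it is bounded below by a smooth metric on $X$. Our main result (Theorem~\ref{main}) states that \emph{$\dmin=\dmax$ holds in all degrees for all admissible metrics if and only if $E$ is pluripolar}. It is also equivalent to require this for functions only. Thus uniqueness does pass from functions to differential forms once it is asked of all admissible metrics.

The set $E$ need not carry any analytic structure. The metric may grow and oscillate arbitrarily near $E$, and its volume may be infinite. In this generality we also obtain the Hodge and Lefschetz decompositions of $L^2$-harmonic forms (Corollary~\ref{hodge}). Sufficiency of pluripolarity holds on singular spaces as well (Theorem~\ref{spaces}). We do not address essential self-adjointness, which already fails when $E$ is a divisor.

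The place of domination is taken by a weighted estimate (Theorem~\ref{cutoff}). On a complete K\"ahler manifold, forms can be cut off across the level sets of a pluriharmonic function $\phi$ at a cost that depends only on the dimension, and not on $d\phi$. The algebraic input consists of Simpson's K\"ahler identities and his rescaling of Higgs fields \cite{Sim}. The estimate leads to a criterion for arbitrary K\"ahler manifolds (Theorem~\ref{criterion}). Its proof approximates the given metric by complete ones, an idea that goes back in this context to Ohsawa \cite{Ohs}.

Section~\ref{s1} contains the background on differentials and K\"ahler identities. The weighted estimate is proved in Section~\ref{s2} and the uniqueness criterion in Section~\ref{s3}. Section~\ref{s4} applies the criterion to pluripolar sets. Appendix~\ref{app} constructs the metrics that show the necessity of pluripolarity.

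\section{Differentials and twisted K\"ahler identities}\label{s1}

We will compare closed operators through the orthogonal projections onto their graphs. This section sets up the notation and computes these projections for twisted exterior derivatives. For the standard facts we refer to \cite{BL92,Dem}.

\medskip

A \emph{differential} on a Hilbert space $H$ is a closed, densely defined operator $a$ whose range lies in its kernel. Its Laplacian $\Delta(a)=aa^*+a^*a$ is the generator of the closed form $\norm{au}^2+\norm{a^*u}^2$. The resolvents of $\Delta(a)$ commute with $a$ and $a^*$. Let $G(a)\subset H\oplus H$ be the graph of $a$ and $P(a)$ the orthogonal projection onto it. With $R=(1+\Delta(a))^{-1}$ we have
\begin{equation}\label{graph}
P(a)=\begin{pmatrix}1-a^*aR&a^*R\\ aR&aa^*R\end{pmatrix},\qquad R=P(a)_{11}-P(a)_{22}.
\end{equation}
Bounded operators on $H$ act diagonally on $H\oplus H$. The norm distance of two orthogonal projections is the largest distance from a unit vector in the range of one to the range of the other. Hence, for a closed subspace $W$ and an invertible operator $T$,
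\begin{equation}\label{gap}
\norm{P_W-P_{TW}}\le\max\{\norm{T-1},\norm{T^{-1}-1}\}.
\end{equation}

From now on $(M,\omega)$ is a K\"ahler manifold of complex dimension $n\ge1$, not necessarily connected. Forms take values in a fixed flat unitary vector bundle, which we suppress in the notation. Let $H$ be the space of $L^2$-forms of all degrees, $d=\partial+\db$ the exterior derivative and $\delta$ its formal adjoint. Then $\dmin$ and $\dmax$ are differentials with $\dmax^*=\delta_{\min}$ and $\dmin^*=\delta_{\max}$. We write $L$ for multiplication by $\omega$, $\Lambda=L^*$, and $N$ for the operator that multiplies $(p,q)$-forms by $p$.

\begin{lemma}\label{star}
If $\Delta(\dmax)$ commutes with $L$ and $N$, then $\dmin=\dmax$.
\end{lemma}
\begin{proof}
The operator $\Delta=\Delta(\dmax)$ is self-adjoint and preserves degrees. So it also commutes with $\Lambda$ and with the projections onto $(p,q)$-forms. By Weil's formula, the complex linear Hodge star acts on each summand of the Lefschetz decomposition of $(p,q)$-forms as a multiple of a power of $L$ or $\Lambda$. Hence $\Delta$ commutes with $*$. On the other hand, $\delta=-{*}d{*}$ gives $*\Delta(\dmax)=\Delta(\dmin)*$. Thus $\Delta=\Delta(\dmin)$.

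For $u\in\dom\dmax$ the forms $u_t=(1+t\Delta)^{-1}u$ now belong to $\dom\dmin$. As $t\searrow0$, we have $u_t\to u$ and $du_t=(1+t\Delta)^{-1}du\to du$. So $u\in\dom\dmin$.
\end{proof}

Assume for the rest of this section that $M$ is complete. Let $a$ be a first order differential operator with smooth coefficients, bounded principal symbol and $a^2=0$. By \cite{Gaf,Cher}, its minimal and maximal extensions agree, and the compactly supported smooth forms are a core for its Laplacian. We denote the closed extension by $a$ again.

Let $\phi$ be a real pluriharmonic function on $M$. Write $\theta$ and $\bar\theta$ for exterior multiplication by $\partial\phi$ and $\db\phi$. For $\sigma,\nu\in\IR$ put
\begin{gather*}
A=\db+\nu\bar\theta-\sigma\theta,\qquad B=\partial-\nu\theta-\sigma\bar\theta,\\
d_{\sigma,\nu}=A+B=d-(\sigma+\nu)\theta-(\sigma-\nu)\bar\theta.
\end{gather*}
Parts (a) and (b) of the next lemma are Simpson's identities \cite{Sim} in a simple special case.

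\begin{lemma}\label{identities}
Let $\Box=\Delta(A)$.
\begin{itemize}
\item[(a)] $\Box$ commutes with $L$, and $\Delta(A+\lambda B)=(1+\lambda^2)\Box$ for $\lambda\in\IR$.
\item[(b)] $2A=d_{\sigma,\nu}+i[d_{\sigma,\nu}^*,L]$ on $\dom\Box$.
\item[(c)] There is an absolute constant $C$ such that $\norm{P(A+\lambda B)-P(A+B)}\le C\abs{\lambda-1}$ for $\frac12\le\lambda\le2$.
\end{itemize}
\end{lemma}
\begin{proof}
We first compute on compactly supported smooth forms. Since $\partial\db\phi=0$, the operators $\partial,\db,\theta,\bar\theta$ anticommute and have square zero. They also commute with $L$. Thus $A^2=B^2=AB+BA=0$. The K\"ahler identities read $[\Lambda,\partial]=i\db^*$ and $[\Lambda,\db]=-i\partial^*$. Taking commutators with $\phi$ gives $[\Lambda,\theta]=-i\bar\theta^*$ and $[\Lambda,\bar\theta]=i\theta^*$. Therefore
\[
[\Lambda,A]=-iB^*,\qquad[\Lambda,B]=iA^*.
\]
As in the untwisted case, this implies $AB^*+B^*A=0$, $\Delta(A)=\Delta(B)$ and $[\Box,L]=0$. Taking adjoints gives $i[A^*+B^*,L]=A-B$.

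Let $Y,Z\in\{A,B,A^*,B^*\}$. They commute with $\Box$, and $\Box u=Z^*Zu+ZZ^*u$ is an orthogonal sum. Hence $\norm{Zu}^2\le\langle\Box u,u\rangle$ and
\[
\norm{YZu}^2\le\langle\Box Zu,Zu\rangle=\langle Z^*Zu,\Box u\rangle\le\norm{\Box u}^2.
\]
By the core property, these identities and estimates extend to $\dom\Box$. This proves (a) and (b).

For (c) we use \eqref{graph}. Apart from the constant $1$, each entry of $P(A+\lambda B)$ is a sum of at most four terms
\[
\lambda^k\,W(1+\Box)^{-1}\,f_\lambda(\Box),\qquad f_\lambda(t)=\frac{1+t}{1+(1+\lambda^2)t}.
\]
Here $0\le k\le2$, and $W$ is of the form $Z$ or $YZ$, so that $\norm{W(1+\Box)^{-1}}\le1$. Finally, $f_\lambda(t)$ is bounded and Lipschitz in $\lambda\in[\frac12,2]$, uniformly in $t\ge0$.
\end{proof}

\section{A weighted estimate on complete K\"ahler manifolds}\label{s2}

In this section we prove the estimate on which the article rests. Let $M$ be a complete K\"ahler manifold and $\phi$ a bounded real pluriharmonic function on it. We set
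\[
d_s=d_{s,0}=e^{s\phi}de^{-s\phi},\qquad G_s=G(d_s)=e^{s\phi}G_0,\qquad P_s=P(d_s).
\]
Note that $G_s^\perp=e^{-s\phi}G_0^\perp$. Boundedness of $\phi$ is used only qualitatively. All constants depend on $n$ alone.

\medskip

We first show that $P_s$ is uniformly continuous as a function of $\log s$.

\begin{lemma}\label{continuity}
There is $\kappa=\kappa(n)\in(0,1]$ such that $\norm{P_s-P_{s'}}\le\frac12$ whenever $0<s\le s'\le(1+\kappa)s$.
\end{lemma}
\begin{proof}
Let $\lambda=e^\mu$ with $\abs\mu\le\frac1{2n}$. The operators $\partial$ and $\theta$ raise $N$ by one, while $\db$ and $\bar\theta$ commute with $N$. Hence
\[
\lambda^{-N}(A+\lambda B)\lambda^N=d-(\lambda^{-1}\sigma+\nu)\theta-(\lambda\sigma-\nu)\bar\theta=d_{\sigma\cosh\mu,\,\nu-\sigma\sinh\mu}.
\]
The graph of the operator on the right is therefore $\lambda^{-N}G(A+\lambda B)$. We have $\abs{\lambda-1}\le2\abs\mu$ and $\norm{\lambda^{\pm N}-1}\le2n\abs\mu$. So Lemma~\ref{identities}(c) and \eqref{gap} give
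\begin{equation}\label{step}
\norm{P(d_{\sigma,\nu})-P(d_{\sigma\cosh\mu,\,\nu-\sigma\sinh\mu})}\le2(C+n)\abs\mu
\end{equation}
for all $\sigma,\nu\in\IR$.

We apply \eqref{step} twice. The first step leads from $(s,0)$ to $(s\cosh\mu,-s\sinh\mu)$. For the second step we use the parameter $\mu'$ defined by $\sinh\mu'=-\tanh\mu$, which satisfies $\abs{\mu'}\le\abs\mu$. This step ends at
\[
\bigl(s\cosh\mu\sqrt{1+\tanh^2\mu},\,0\bigr)=\bigl(s\sqrt{\cosh2\mu},\,0\bigr).
\]
Thus $\norm{P_s-P_{s\sqrt{\cosh2\mu}}}\le4(C+n)\abs\mu$. The claim follows with $\kappa=\sqrt{\cosh2\mu_0}-1$, where $\mu_0=\frac1{8(C+n)}$.
\end{proof}

Continuity improves to a commutator bound by the conjugation method of Coifman, Rochberg and Weiss \cite{CRW}.

\begin{proposition}\label{commutator}
For all $s>0$ we have $\norm{[\phi,P_s]}\le\dfrac6{\kappa s}$.
\end{proposition}
\begin{proof}
Consider the entire function $\Pi_\tau=e^{\tau\phi}P_se^{-\tau\phi}$. Let first $\tau$ be real with $\abs\tau\le\kappa s/3$. Then $\Pi_\tau$ is the idempotent with range $G_{s+\tau}$ and kernel $e^{\tau\phi}G_s^\perp=G_{s-\tau}^\perp$. In particular, $P_{s-\tau}\Pi_\tau=P_{s-\tau}$. Lemma~\ref{continuity} gives $\norm{P_{s+\tau}-P_{s-\tau}}\le\frac12$. Hence
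\[
\norm{\Pi_\tau z}=\norm{P_{s+\tau}\Pi_\tau z}\le\norm{P_{s-\tau}z}+\tfrac12\norm{\Pi_\tau z},
\]
and so $\norm{\Pi_\tau}\le2$. Since $e^{it\phi}$ is unitary for real $t$, the same bound holds on the strip $\abs{\Re\tau}\le\kappa s/3$. The derivative of $\Pi_\tau$ at $\tau=0$ is $[\phi,P_s]$, and Cauchy's estimate completes the proof.
\end{proof}

The bound on the commutator is square integrable at $s=\infty$. This allows a logarithmic convexity argument in the style of Agmon and Nirenberg \cite{AN}.

\begin{theorem}\label{cutoff}
Assume that $\phi\le0$, and let $T>0$. Let $z\in H\oplus H$ agree on $\{\phi>-T\}$ with some $z_0\in G_0$. Then, for all $s>0$,
\[
\dist(e^{s\phi}z,G_s)\le C_n\,e^{-sT/2}\norm z,
\]
where $C_n$ depends only on $n$.
\end{theorem}
\begin{proof}
We may assume $z\notin G_0$. Put $x_s=(1-P_s)e^{s\phi}z$ and $f(s)=\norm{x_s}^2>0$. By assumption,
\begin{equation}\label{trivial}
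f(s)\le\norm z^2\qquad\text{and}\qquad f(s)\le e^{-2sT}\norm{z-z_0}^2.
\end{equation}
If $J$ denotes the inclusion of $G_0$, then $P_s=e^{s\phi}J(J^*e^{2s\phi}J)^{-1}J^*e^{s\phi}$. So $P_s$ is smooth in $s$, with derivative $\phi P_s+P_s\phi-2P_s\phi P_s$. It follows that $x_s'=\phi x_s-2P_s\phi x_s$. As $P_sx_s=0$, we obtain
\[
f'=2\langle\phi x_s,x_s\rangle,\qquad f''=4\norm{\phi x_s}^2-8\norm{P_s\phi x_s}^2.
\]
Now $(f')^2\le4f\norm{\phi x_s}^2$ and $P_s\phi x_s=[P_s,\phi]x_s$. Proposition~\ref{commutator} therefore yields
\[
(\log f)''\ge-K/s^2,\qquad K=8(6/\kappa)^2.
\]
Thus $(\log f)'(s)-K/s$ is nondecreasing. By the second bound in \eqref{trivial} it can never exceed $-2T$. Integrating over $[s/2,s]$ and using the first bound in \eqref{trivial}, we arrive at
\[
f(s)\le2^Ke^{-sT}f(s/2)\le2^Ke^{-sT}\norm z^2.\qedhere
\]
\end{proof}

\begin{remark}
The point of the theorem is that $z_0$ does not appear in the conclusion. Below, $z_0$ comes from a cut-off function of $\phi$, and we will have no control at all over its norm.
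\end{remark}

\section{A criterion for form uniqueness}\label{s3}

We return to an arbitrary K\"ahler manifold $(M,\omega)$ and prove our abstract result. A curve $[0,1)\to M$ is called \emph{divergent} if it eventually leaves every compact set. Thus $M$ is complete if and only if every divergent curve has infinite length.

\begin{definition}
A \emph{barrier} for $M$ is a sequence of locally Lipschitz functions $\phi_j\colon M\to[-j,0]$, each with bounded gradient, such that
\begin{itemize}
\item[(B1)] $\phi_j$ is pluriharmonic on $M_j=\{\phi_j>-j\}$,
\item[(B2)] $\phi_j$ tends to $-j$ along every divergent curve of finite length,
\item[(B3)] $(\phi_j)$ is bounded in $L^1_{\mathrm{loc}}(M)$.
\end{itemize}
\end{definition}

The gradient bound may depend on $j$ in any way. On a complete manifold one can take $\phi_j=0$.

Fix a barrier. Let $h\ge0$ be a smooth function on $(0,\infty)$ with $h(t)=t^{-2}$ near $0$ and $h(t)=0$ for $t\ge1$. By (B1),
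\[
\omega_j=\omega+h(\phi_j+j)\,i\partial\phi_j\wedge\db\phi_j
\]
is a K\"ahler metric on $M_j$. It equals $\omega$ on $\{\phi_j\ge1-j\}$. It is also complete. Indeed, $\log(\phi_j+j)$ has bounded gradient with respect to $\omega_j$. So $\phi_j$ stays away from $-j$ on any curve of finite $\omega_j$-length. By (B2) such a curve converges in $M$, and its limit lies in $M_j$.

Let $H_j$ be the space of $L^2$-forms on $(M_j,\omega_j)$. On $H_j$ we have the differentials
\[
d_{j,s}=d-s\,d\phi_j\wedge{},\qquad A_{j,s}=\db-s\,\partial\phi_j\wedge{},\qquad s>0.
\]
Let $I_j\colon H\to H_j$ be multiplication by the indicator function of $\{\phi_j>1-j\}$. It is a contraction that intertwines $L$, $\Lambda$ and $N$. By (B3) we have $\langle I_jx,I_jy\rangle\to\langle x,y\rangle$ for $x,y\in H$.

We will let first $j\to\infty$ and then $s\to0$. For numbers $c_{j,s}\ge0$ we write $c_{j,s}\to0$ if
\[
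\lim_{s\searrow0}\limsup_{j\to\infty}c_{j,s}=0.
\]
For uniformly bounded operators $T_{j,s}$ on $H_j$ and a bounded operator $T$ on $H$, we write $T_{j,s}\to T$ if $\norm{T_{j,s}I_jx-I_jTx}\to0$ for all $x\in H$. The same notation is used on $H\oplus H$. It suffices to test this convergence on a dense set. Limits are unique and respect sums and products, and limits of self-adjoint operators are self-adjoint. Moreover,
\begin{equation}\label{rescale}
T_{j,s}\to T\quad\text{implies}\quad T_{j,ts}\to T\quad\text{for every fixed }t>0.
\end{equation}

The next lemma shows that the weights select the maximal extension.

\begin{lemma}\label{limit}
We have $P(d_{j,s})\to P(\dmax)$.
\end{lemma}
\begin{proof}
Fix a smooth function $\chi\colon\IR\to[0,1]$ with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$.

\emph{Step 1.} If $z=(u,du)\in G(\dmax)$, then $\dist(I_jz,G(d_{j,s}))\to0$.

The function $\zeta=\chi(\phi_j+j-3)$ has bounded gradient and is supported where $\omega_j=\omega$. Hence $z_0=(\zeta u,d(\zeta u))$ belongs to the graph of $d$ on $M_j$. It agrees with $I_jz$ on $\{\phi_j>2-j\}$. Theorem~\ref{cutoff} gives
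\[
\dist\bigl(e^{s\phi_j}I_jz,G(d_{j,s})\bigr)\le C_ne^{-s(j-2)/2}\norm z\to0.
\]
Furthermore, $\norm{(1-e^{s\phi_j})z}\to0$. For bounded $z$ with compact support this follows from $(1-e^{s\phi_j})^2\le s\abs{\phi_j}$ and (B3). For general $z$ it follows by density.

\emph{Step 2.} If $z\in G(\dmax)^\perp$, then $\dist(I_jz,G(d_{j,s})^\perp)\to0$.

Since $\dmax^*=\delta_{\min}$, we may assume that $z=(-\delta v,v)$, where $v$ is smooth with compact support $K$. Let $S=s^{-1/2}$, $j>2S+1$ and $\psi=\chi(\phi_j/S)$.

We first estimate $d\psi$. Let $g$ be the function with $g''=(\chi')^2$, $g'=0$ on $(-\infty,-2]$ and $g(0)=0$. Then $\abs{g(t)}\le c\abs t$ for some $c$. The function $g(\phi_j/S)$ is smooth on $M$. As pluriharmonic functions are harmonic, $\operatorname{div}\nabla g(\phi_j/S)=\abs{d\psi}^2$. Choose $0\le\eta\in C_c^\infty(M)$ with $\eta=1$ on $K$. Then (B3) gives
\[
\int_K\abs{d\psi}^2\le\int_Mg(\phi_j/S)\operatorname{div}\nabla\eta\le\frac{C_K}S.
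\]
Also by (B3), the volume of $K\cap\{\phi_j<-S\}$ is at most $C_K/S$.

The form $\psi v$ is smooth and has compact support in $\{\phi_j\ge-2S\}$, where $\omega_j=\omega$. Hence
\[
y=e^{-s\phi_j}(-\delta(\psi v),\psi v)\in G(d_{j,s})^\perp.
\]
On the support of $\psi$ we have $1\le e^{-s\phi_j}\le e^{2\sqrt s}$. The two estimates above therefore give
\[
\norm{y-I_jz}\le C_v\bigl(e^{2\sqrt s}-1+e^{2\sqrt s}s^{1/4}\bigr)\to0.
\]
The two steps together prove the lemma.
\end{proof}

The operators $A_{j,s}$ for different $s$ are conjugate to each other. We now show that this forces the limit to respect the bidegree.

\begin{theorem}\label{criterion}
Let $M$ be a K\"ahler manifold that admits a barrier. Then $\dmin=\dmax$ in all degrees, and the associated Laplacian commutes with $L$ and $N$.
\end{theorem}
\begin{proof}
Put $R=(1+\Delta(\dmax))^{-1}$ and $R_{j,s}=(1+\Delta(d_{j,s}))^{-1}$. By Lemma~\ref{limit} and \eqref{graph} we have $R_{j,s}\to R$, and the operators $d_{j,s}R_{j,s}$ and $d_{j,s}^*R_{j,s}$ converge as well. Each $R_{j,s}$ commutes with $L$ by Lemma~\ref{identities}(a). Hence so does $R$.

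Let $Q^{j,s}=P(\sqrt2A_{j,s})$. We claim that these projections converge. By Lemma~\ref{identities}(a), the differentials $\sqrt2A_{j,s}$ and $d_{j,s}$ have the same Laplacian. So \eqref{graph} and Lemma~\ref{identities}(b) give
\[
Q^{j,s}_{21}=\tfrac1{\sqrt2}\bigl(d_{j,s}R_{j,s}+i[d_{j,s}^*R_{j,s},L]\bigr).
\]
Thus $Q^{j,s}_{21}$ converges to an operator $Q_{21}$. Taking adjoints in the formula shows that $Q^{j,s}_{12}$ converges to an operator $Q_{12}$. Again by \eqref{graph},
\[
Q^{j,s}_{11}R_{j,s}=R_{j,s}-Q^{j,s}_{12}Q^{j,s}_{21}.
\]
Consequently, $\norm{Q^{j,s}_{11}I_jRx-I_j(R-Q_{12}Q_{21})x}\to0$ for all $x\in H$. The $Q^{j,s}_{11}$ are contractions and $R$ has dense range. Hence $Rx\mapsto(R-Q_{12}Q_{21})x$ extends to a contraction $Q_{11}$, and $Q^{j,s}_{11}\to Q_{11}$. Finally, $Q^{j,s}_{22}=Q^{j,s}_{11}-R_{j,s}$ converges. This proves that $Q^{j,s}\to Q$ for an orthogonal projection $Q$ with $Q_{11}-Q_{22}=R$.

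For $t>0$ we have $t^NA_{j,s}t^{-N}=A_{j,ts}$. So $t^N$ maps the range of $Q^{j,s}$ onto the range of $Q^{j,ts}$, and
\[
Q^{j,ts}\,t^NQ^{j,s}=t^NQ^{j,s}.
\]
By \eqref{rescale} this becomes $Qt^NQ=t^NQ$ in the limit. The left side is self-adjoint, so $Q$ commutes with $t^N$. Hence $R=Q_{11}-Q_{22}$ commutes with $N$. Lemma~\ref{star} finishes the proof.
\end{proof}

A barrier cannot be replaced by uniqueness for functions, as the following example shows.

\begin{example}\label{nil}
Let $Y$ be a compact quotient of the Heisenberg group. It has a coframe $\alpha,\beta,\eta$ with $d\alpha=d\beta=0$ and $d\eta=\alpha\wedge\beta$. On $M=(0,\infty)\times Y$ consider the metric
\[
d\tau^2+\eta^2+\tau(\alpha^2+\beta^2).
\]
Declaring $d\tau+i\eta$ and $\alpha+i\beta$ to be of type $(1,0)$ makes it K\"ahler, with K\"ahler form $d(\tau\eta)$. The volume density is $\tau$.

Bounded functions are dense in $W^{1,2}(M)$, and the logarithmic cut-off functions $\chi_k(\tau)$ at $\tau=0$ satisfy $\int\abs{\chi_k'}^2\tau\,d\tau\to0$. The end $\tau=\infty$ is complete. Hence $\dmin=\dmax$ on functions.

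Now let $\chi\in C_c^\infty([0,\infty))$ equal $1$ near $0$. Since $\abs\alpha^2=\abs{\eta\wedge\beta}^2=1/\tau$, the forms $u=\chi\alpha$ and $v=\chi\,\eta\wedge\beta$ belong to $\dom\dmax$. But $\int_Md(u\wedge v)=\pm\int_Y\alpha\wedge\beta\wedge\eta\neq0$. So $u\notin\dom\dmin$.
\end{example}

\section{Applications to pluripolar sets}\label{s4}

In this section we construct barriers near pluripolar sets (Theorem~\ref{spaces}) and deduce the characterization announced in the introduction (Theorem~\ref{main}). We then turn to harmonic forms and to examples.

\medskip

A subset of a complex manifold is \emph{pluripolar} if it is locally contained in the set where a plurisubharmonic function, not identically $-\infty$, takes the value $-\infty$. In $\IC^n$ such a function can be chosen globally by Josefson's theorem, and countable unions of pluripolar sets are pluripolar. We need two further facts.
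\begin{itemize}
\item (Siciak) Let $K\subset\IC^n$ be compact and pluripolar. For every $j$ there is a polynomial $p_j$ of some degree $m_j\ge1$ with
\begin{equation}\label{siciak}
\max_{\abs z\le1}\abs{p_j(z)}=1\qquad\text{and}\qquad\abs{p_j}\le e^{-jm_j}\ \text{ on }K.
\end{equation}
This says that the extremal function of $K$ is unbounded on the unit ball, see \cite[Chapter~5]{Kli}.
\item (Compactness) Let a sequence of plurisubharmonic functions on a connected complex manifold be locally uniformly bounded above. Then it is bounded in $L^1_{\mathrm{loc}}$, unless a subsequence tends to $-\infty$ locally uniformly, see \cite[Chapter~1]{GZ}.
\end{itemize}

\begin{definition}
Let $X$ be a compact reduced complex space of pure dimension $n$, and let $E\subset X$ be a closed set containing the singular locus. A K\"ahler metric $\omega$ on $X\setminus E$ is \emph{admissible} if every point of $X$ has a neighborhood with an embedding into some $\IC^r$ in which $\omega\ge c\,i\partial\db\abs z^2$ for some $c>0$.
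\end{definition}

\begin{theorem}\label{spaces}
Let $X$ and $E$ be as above and assume that $E\cap X_{\mathrm{reg}}$ is pluripolar. For every admissible metric and every flat unitary bundle on $M=X\setminus E$ we have $\dmin=\dmax$ in all degrees. The associated Laplacian commutes with $L$ and $N$.
\end{theorem}
\begin{proof}
\emph{Step 1. A local model.} Embed a neighborhood of a given point into $\IC^r$ so that the point becomes the origin. By the local parametrization theorem \cite[Chapter~II]{Dem} we can arrange that the projection $\pi$ onto the first $n$ coordinates is a finite branched covering near the origin. Let $B_\rho$ be the ball of radius $\rho<1$ in $\IC^r$. We choose $\rho$ so small that $X\cap\overline{B_\rho}$ is a compact subset of the domain of this covering, and that $\omega\ge c\,i\partial\db\abs z^2$ there.

Let $\gamma$ be a smooth convex function on $[0,\rho^2)$ that vanishes on $[0,\rho^2/4]$ and satisfies $\gamma''(t)=(\rho^2-t)^{-2}$ near $\rho^2$. We equip $M'=M\cap B_\rho$ with the K\"ahler metric
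\[
\omega'=\omega+i\partial\db\gamma(\abs z^2).
\]
It agrees with $\omega$ in $B_{\rho/2}$. A curve of finite $\omega'$-length has finite Euclidean length and stays away from $\partial B_\rho$. If it is divergent, it therefore converges to a point of $E\cap B_\rho$.

\emph{Step 2. A barrier for $M'$.} The compact set $K=\pi(E\cap\overline{B_\rho})$ is pluripolar. Indeed, it is covered by the branch locus and countably many biholomorphic images of pluripolar sets. Choose $p_j$ as in \eqref{siciak} and put
\[
v_j=\frac1{m_j}\log\abs{p_j},\qquad\phi_j=\max\{v_j\circ\pi,-j\}\quad\text{on }M'.
\]
Then $\phi_j$ takes values in $[-j,0]$. It is Lipschitz for the Euclidean metric, so its $\omega'$-gradient is bounded. Condition (B1) is clear, and (B2) follows from Step~1 and \eqref{siciak}.

By the Bernstein--Walsh inequality, $v_j\le\log^+\abs z$. Moreover, the maximum of $v_j$ on the closed unit ball is $0$. By compactness, $(v_j)$ is bounded in $L^1_{\mathrm{loc}}(\IC^n)$. Every component of $M'$ contains an open set on which $\pi$ is biholomorphic. Compactness therefore also shows that $(v_j\circ\pi)$ is bounded in $L^1_{\mathrm{loc}}(M')$. This gives (B3), so Theorem~\ref{criterion} applies to $(M',\omega')$.

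\emph{Step 3. Passage to $M$.} Cover $X$ by finitely many of the balls $B_{\rho/2}$. Choose a subordinate partition of unity that is smooth in the local embeddings. Its members have bounded $\omega$-gradient because $\omega$ is admissible. For a member $\eta$ let $\tilde\eta$ be a cut-off function that is supported in the same ball and equals $1$ near $\supp\eta$.

Let $u\in\dom\dmax$ on $M$. By Step~2, $\eta u$ is a limit in the graph norm of compactly supported smooth forms on $M'$. After multiplication by $\tilde\eta$ these forms approximate $\eta u$ on $M$. Summing over $\eta$ gives $u\in\dom\dmin$.

On both $M$ and $M'$ the Laplacian is now the generator of the form
\[
q(u,v)=\langle du,dv\rangle+\langle\delta u,\delta v\rangle,\qquad\dom q=\{u\mid u,du,\delta u\in L^2\}.
\]
An operator $T\in\{L,N\}$ commutes with the Laplacian if and only if $T$ and $T^*$ preserve $\dom q$ and $q(Tu,v)=q(u,T^*v)$. This holds on $M'$. As $T$ and $q$ are local, it holds on $M$ for the pairs $\eta u,\tilde\eta v$, and hence for the pairs $\eta u,v$. Summing over $\eta$ completes the proof.
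\end{proof}

We can now state the main result. A \emph{covariant Schr\"odinger form} is a form $\int\abs{\nabla\Phi}^2+\langle W\Phi,\Phi\rangle$ on the sections of a Hermitian vector bundle, where $\nabla$ is a metric connection and $W\ge0$ is locally integrable. Its Dirichlet and Neumann realizations are its minimal and maximal closed realizations.

\begin{theorem}\label{main}
Let $X$ be a compact connected K\"ahler manifold and $E\subsetneq X$ a closed set. The following assertions are equivalent.
\begin{itemize}
\item[(i)] The set $E$ is pluripolar.
\item[(ii)] For every admissible metric, $W^{1,2}_0(X\setminus E)=W^{1,2}(X\setminus E)$.
\item[(iii)] For every admissible metric, the Dirichlet and Neumann realizations of every covariant Schr\"odinger form on $X\setminus E$ agree.
\item[(iv)] For every admissible metric and every flat unitary bundle on $X\setminus E$, we have $\dmin=\dmax$ in all degrees.
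\end{itemize}
\end{theorem}
\begin{proof}
Theorem~\ref{spaces} gives (i)$\implies$(iv). Assertion (ii) is the case of degree zero and the trivial line bundle in (iv). The equivalence of (ii) and (iii) holds for each single metric by \cite[Section~3]{LSW}. The implication (ii)$\implies$(i) is Theorem~\ref{converse} in the appendix.
\end{proof}

Let $\H^k$ be the space of $L^2$-forms of degree $k$ with $du=0$ and $\delta u=0$. Let $\H^{p,q}$ be the subspace of forms of type $(p,q)$.

\begin{corollary}\label{hodge}
In the situation of Theorem~\ref{spaces} we have $\H^k=\bigoplus_{p+q=k}\H^{p,q}$, and $L^k\colon\H^{n-k}\to\H^{n+k}$ is an isomorphism for $0\le k\le n$. If $X$ is smooth, the bundle is trivial and $\omega$ has finite volume, then orthogonal projection embeds $H^k(X,\IC)$ into $\H^k$.
\end{corollary}
\begin{proof}
Since $\dmin=\dmax$, the space $\H^k$ is the kernel of the Laplacian in degree $k$. The Laplacian commutes with $N$ and with $L^k$, and $L^k$ is an isomorphism between the $L^2$-forms of degrees $n-k$ and $n+k$. This proves the first two claims.

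In the last situation, smooth forms on $X$ are $\omega$-bounded and hence belong to $\dom\dmax$. Exact ones are orthogonal to $\H^k$. Suppose that a closed smooth $k$-form $\alpha$ is orthogonal to $\H^k$. Then it lies in the closure of the range of $\dmin$. So $\int_M\alpha\wedge\beta=0$ for all closed smooth forms $\beta$ on $X$. As $E$ is a null set, Poincar\'e duality shows that $\alpha$ is exact.
\end{proof}

\begin{example}
For $n\ge2$, a compact real analytic arc is pluripolar and hence negligible for all admissible metrics. On the other hand, there are $C^\infty$ arcs in $\IC^2$ that are not pluripolar \cite{DF}. Such an arc has real codimension three, so it is polar for every smooth metric on $\IC P^2$. By Theorem~\ref{main}, uniqueness nevertheless fails for some admissible metric on its complement. Thus no condition on the Hausdorff dimension can replace (i).
\end{example}

\begin{remark}
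\begin{itemize}
\item The lower bound on $\omega$ cannot be dropped. Let $E$ be a line in $\IC P^2$, and map its complement biholomorphically onto a Fatou--Bieberbach domain that is not dense in $\IC^2$. For the pull-back of the Euclidean metric, $W^{1,2}_0\ne W^{1,2}$.
\item If $E$ is the singular locus of a projective variety and $\omega$ is the induced metric, Theorem~\ref{spaces} reduces to the statement conjectured in \cite{GL}. In that case one function vanishing on $E$ provides the barrier locally. For a general pluripolar set the degrees $m_j$ can grow arbitrarily fast, and this is why the constant in Theorem~\ref{cutoff} has to be universal.
\end{itemize}
\end{remark}

\appendix

\section{Metrics that detect a non-pluripolar set}\label{app}

The idea that a non-pluripolar set has positive capacity for some K\"ahler-type Dirichlet form is due to Fukushima and Okada \cite{FO}. Their forms have singular coefficients. We need a metric that is smooth outside the set, so we give a proof.

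Let $(X,\omega_X)$ be a compact connected K\"ahler manifold, and normalize $d^c$ so that $dd^c=i\partial\db$. A function $u$ is \emph{$\omega_X$-psh} if adding a local potential of $\omega_X$ makes it plurisubharmonic. We use the following results; see \cite{GZ} for (P1)--(P3) and \cite{Ric,Dem92} for (P4).
\begin{itemize}
\item[(P1)] For bounded $\omega_X$-psh $u$, the Bedford--Taylor measure $(\omega_X+dd^cu)^n$ has total mass $\int_X\omega_X^n$, and $du\wedge d^cu\wedge(\omega_X+dd^cu)^{n-1}$ has finite mass. A compact set that is not pluripolar has positive measure for one of the measures $(\omega_X+dd^cu)^n$.
\item[(P2)] If $u\le w$ are bounded and $\omega_X$-psh, then $(\omega_X+dd^cw)^n\ge(\omega_X+dd^cu)^n$ on $\{u=w\}$.
\item[(P3)] Every $\omega_X$-psh function is a decreasing limit of smooth ones.
\item[(P4)] Let $w$ be continuous and $\omega_X$-psh on an open set, and let $\epsilon>0$ be a continuous function there. Then there is a smooth $2\omega_X$-psh function $\tilde w$ on this set with $w\le\tilde w\le w+\epsilon$.
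\end{itemize}

\begin{theorem}\label{converse}
Let $E\subsetneq X$ be closed and not pluripolar. Then $M=X\setminus E$ carries a K\"ahler metric $\omega\ge\omega_X$ of finite volume such that $1\notin W^{1,2}_0(M,\omega)$.
\end{theorem}
\begin{proof}
If $E$ has positive Lebesgue measure, take $\omega=\omega_X$. Indeed, $1\in W^{1,2}_0(M)$ would make the indicator function of $M$ an element of $W^{1,2}(X)$ with vanishing gradient, which is impossible on the connected manifold $X$. So assume that $E$ is a null set.

\emph{Step 1. A continuous potential.} By (P1) there is a bounded $\omega_X$-psh function $u$ such that $\mu=(\omega_X+dd^cu)^n$ charges $E$. Let $u_k\searrow u$ be smooth and $\omega_X$-psh. By Egorov's theorem there is a compact set $K\subset E$ with $\mu(K)>0$ and $\epsilon_k=\sup_K(u_k-u)\searrow0$. Put
\[
w=\sup_k(u_k-\epsilon_k),\qquad w_l=\max_{k\le l}(u_k-\epsilon_k).
\]
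For $k\ge l$ we have $u_k-\epsilon_k\le u_l\le w_l+\epsilon_l$. Hence $w_l\le w\le w_l+\epsilon_l$, and so $w$ is continuous and $\omega_X$-psh. Moreover, $w\ge u$, with equality on $K$.

\emph{Step 2. The metric.} Apply (P4) on $M$ with $\epsilon=\dist(\cdot,E)$, and set $\tilde w=w$ on $E$. Then $\tilde w$ is continuous on $X$. It is $2\omega_X$-psh on all of $X$: at points of $E$ the required sub-mean value inequality is inherited from $w$, because $\tilde w\ge w$ with equality on $E$. Thus
\[
\omega=3\omega_X+dd^c\tilde w\ge\omega_X
\]
is a K\"ahler metric on $M$. Applying (P2) with $3\omega_X$ in place of $\omega_X$ gives $\omega^n(K)\ge\mu(K)>0$. By (P1), and since $E$ is a null set,
\begin{equation}\label{loss}
\int_M\omega^n<\int_X(3\omega_X)^n=\int_M(3\omega_X)^n.
\end{equation}

\emph{Step 3. Non-uniqueness.} Suppose that $\chi_k\in C_c^\infty(M)$ and $\chi_k\to1$ in $W^{1,2}(M,\omega)$. On $M$ we have
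\[
\omega^n-(3\omega_X)^n=dd^c\tilde w\wedge\Theta,\qquad\Theta=\sum_{l=0}^{n-1}\omega^l\wedge(3\omega_X)^{n-1-l}.
\]
The form $\Theta$ is closed and $\omega$-bounded, and $d\tilde w\in L^2(M,\omega)$ by (P1). Therefore
\[
\int_M\bigl(\omega^n-(3\omega_X)^n\bigr)=\lim_{k\to\infty}\int_M\chi_k\,dd^c\tilde w\wedge\Theta=-\lim_{k\to\infty}\int_Md\chi_k\wedge d^c\tilde w\wedge\Theta=0.
\]
This contradicts \eqref{loss}.
\end{proof}

\end{document}
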